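\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\del}{\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}

\title{Chern-Ricci flow on non-K\"ahler surfaces with arbitrary initial metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behaviour of the Chern-Ricci flow on Inoue surfaces and on minimal
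non-K\"ahler properly elliptic surfaces, for every Hermitian initial metric. The rescaled metrics
$t^{-1}\omega(t)$ converge in $\calC^\infty$, at the rate $1/t$. The limit is the Poincar\'e form when the
initial metric is Gauduchon; in general it solves a twisted Einstein equation which depends on the
initial metric. The Chern-Ricci curvature is always $\calO(t^{-1})$, but the full Chern curvature is
generically of exact order $t^{-1/2}$, even for Gauduchon data. The convergence theorem also holds in all
dimensions for submersions with Calabi-Yau fibres, which need not be K\"ahler.
\end{abstract}

\section{Introduction}
This paper belongs to the general study of immortal geometric flows which change their geometry at
infinite time. In complex dimension one, Isenberg, Mazzeo and Sesum \cite{IMS} showed that if $g(t)$ is a
Ricci flow on an asymptotically conical surface of negative Euler characteristic, then $t^{-1}g(t)$
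converges to a hyperbolic metric with cusps. Their proof combines barriers, the one-sided estimate of
Aronson and B\'enilan \cite{AB}, and the rigidity of eternal limits. Here we use the same one-sided estimate on
compact complex manifolds which need not be K\"ahler, where the hyperbolic geometry appears transversally
to a foliation whose leaves collapse.

A Hermitian metric $\omega = \ii g_{i\bar\jmath}\,dz^i\wedge d\bar z^j$ has Chern-Ricci form
$\Ric(\omega) = -\ddb\log\det g$. On a complex surface, it is called Gauduchon if
$\del\bar\del\omega = 0$. The problem we consider is to describe, as $t\to\infty$, the solution of the
Chern-Ricci flow
\begin{equation}
\del_t\omega = -\Ric(\omega), \qquad \omega(0) = \omega_0,
\label{eq:crf}
\end{equation}
introduced by Gill \cite{Gi} and Tosatti and Weinkove \cite{TW2}. By \cite{TW2} and the classification of
surfaces, a compact non-K\"ahler surface carries an immortal solution precisely when it is a Kodaira
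surface, an Inoue surface, or a minimal properly elliptic surface. On Kodaira surfaces the flow converges
smoothly for all initial data \cite{Gi}.

For the other two classes the picture has been incomplete. Explicit solutions were found in \cite{TW3}.
On elliptic surfaces, Tosatti, Weinkove and Yang \cite{TWY} proved that if $\omega_0$ is Gauduchon, then
$t^{-1}\omega(t)$ converges in $\calC^0$ to the pullback of the hyperbolic metric of the base. On Inoue
surfaces, Fang, Tosatti, Weinkove and Zheng \cite{FTWZ} obtained $\calC^0$ convergence after a conformal
change of $\omega_0$, and Angella and Tosatti \cite{AT} extended this to all Gauduchon metrics. Stronger
conclusions were known for special initial data: H\"older convergence in \cite{FTWZ,Ka}, and smooth
convergence with curvature $\calO(t^{-1})$ in \cite{AT} when $\omega_0$ lies in the $\del\bar\del$-class of
the Tricerri or Vaisman metric. These works leave three questions open; see also the survey \cite{TW4}. Is
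the convergence always smooth? Is the curvature always $\calO(t^{-1})$? What happens if $\omega_0$ is not
Gauduchon?

We answer all three. Each of these surfaces has a holomorphic foliation $\calF$ by flat curves and a
canonical volume form $\Omega$, and $\chi = \ddb\log\Omega$ is a hyperbolic metric transversal to $\calF$.
Call a function basic if it is constant along the leaves. Since the leaves do not expand under the flow,
one may suspect that their initial size is never forgotten, and this turns out to be so.

\begin{thm}
\label{thm:main}
Let $X$ be an Inoue surface or a minimal non-K\"ahler properly elliptic surface, and let $\omega_0$ be any
Hermitian metric on $X$. Let $e^b$ be the average of $\chi\wedge\omega_0/\Omega$ over the closures of the
leaves, and let $\psi$ be the basic solution of
\[
\chi_\infty := \chi + \ddb\psi = e^{\psi-b}\chi.
\]
Then for every $N$ and all $t\geq1$,
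\[
\|t^{-1}\omega(t) - \chi_\infty\|_{\calC^N(X,\omega_0)} \leq C_N\, t^{-1}, \qquad
|\Ric(\omega(t))|_{\omega(t)} \leq C t^{-1}.
\]
In the Gromov-Hausdorff sense, $(X,t^{-1}\omega(t))$ converges to a circle in the first case and to the
base orbifold in the second, with the metric induced by $\chi_\infty$.

If $\omega_0$ is Gauduchon, then $\chi_\infty = \chi$. In general, every transversally positive form
$\chi+\ddb\psi$ with $\psi$ basic is the limit for some $\omega_0$.
\end{thm}

For the full Chern curvature $\Rm$ the answer is negative. Take local coordinates $(w,z)$ in which the
leaves are $\{w = \mathrm{const.}\}$ and $z$ is the affine coordinate along them, and set
\[
\Theta = \del_{\bar z}\big(\del_z (g_0)_{w\bar z} - \del_w (g_0)_{z\bar z}\big).
\]

\begin{thm}
\label{thm:curv}
In the setting of Theorem \ref{thm:main}, if $\Theta\equiv0$ then $|\Rm|\leq Ct^{-1}$. Otherwise
\[
C^{-1}t^{-1/2}\leq\sup_X|\Rm|\leq Ct^{-1/2}
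\]
for all large $t$. The second alternative holds for an open and dense set of Gauduchon metrics.
\end{thm}

The proof of convergence does not depend on the dimension, and gives the following as well.

\begin{thm}
\label{thm:fib}
Let $f:X\to B$ be a holomorphic submersion with connected fibres between compact complex manifolds, with
$0<\dim B<\dim X$. Suppose that the Bott-Chern class $-c_1^{BC}(X)$ contains the pullback of a K\"ahler form
$\chi$ on $B$. For every Hermitian metric $\omega_0$ on $X$ there is a K\"ahler form $\chi_\infty\in[\chi]$
for which the estimates of Theorem \ref{thm:main} hold, with $f^*\chi_\infty$ as the limit. The spaces
$(X,t^{-1}\omega(t))$ converge to $(B,\chi_\infty)$, and $\omega(t)$ converges smoothly on each fibre to a
Chern-Ricci flat metric.
\end{thm}

For K\"ahler $\omega_0$, the limit was identified by Song and Tian \cite{ST}, and smooth convergence is a
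theorem of Hein, Lee and Tosatti \cite{HLT}. These authors also allow singular fibres, which we do not.
Correctors and Liouville theorems on cylinders, both used below, are central to \cite{HT,HLT}. Our higher
order estimates come from a different, $L^2$, argument. We say nothing about the class VII surfaces on
which the flow ends in finite time; for recent work on these, see \cite{AC}.

We proceed as follows. After describing the geometry in \S2, we construct in \S3 an approximate solution
whose error is integrable in time. In \S4, a barrier bounds the difference of the potentials. The
Aronson-B\'enilan estimate converts this into control of the volume form, and from that we control the
metric. In \S5, the rigidity of limits at infinite time shows that the metric is asymptotic to the
approximate solution. This makes the nonlinearity small enough to be absorbed in a linear estimate, which
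is proved in the appendix.

\section{Preliminaries}
Throughout, $X$ is a compact connected complex manifold of dimension $n = m+k$ with a holomorphic foliation
$\calF$ whose leaves have dimension $k$. We are given a volume form $\Omega$ such that
\[
\chi = \ddb\log\Omega
\]
is semipositive with kernel $T\calF$. In foliated coordinates $(w,z)\in\CC^m\times\CC^k$, the form $\chi$ is
a K\"ahler form in $w$, and basic functions depend only on $w$. We consider two cases.

\medskip
\noindent\emph{Case A.} The leaves are the fibres of a map $f:X\to B$ as in Theorem \ref{thm:fib}. We
identify forms on $B$ with their pullbacks.

This includes elliptic fibre bundles over curves of genus at least two. There we let $\chi$ satisfy
$\Ric(\chi) = -\chi$ on $B$ and take $\Omega = \chi\wedge\ii dz\wedge d\bar z$. Every minimal non-K\"ahler
properly elliptic surface is a free quotient of such a bundle by a finite group, which preserves $\chi$ and
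$\Omega$; see \cite{TWY}.

\medskip
\noindent\emph{Case B.} $X = (\HH\times\CC)/\Gamma$ is an Inoue surface of type $S_M$ or $S^+$ \cite{In}.
Write $w = x+\ii y\in\HH$ and $z = p+\ii q$.

For $S_M$, the group $\Gamma$ is generated by $\gamma_0(w,z) = (\lambda w,\mu z)$, where $\lambda>1$ and
$\lambda|\mu|^2 = 1$, and by the translations in a $\gamma_0$-invariant lattice
$\Lambda\subset\RR\times\CC$. For $S^+$, the generators are
\begin{gather*}
\gamma_0(w,z) = (\lambda w,z+z_0), \qquad \gamma_3(w,z) = (w,z+\ell),\\
\gamma_j(w,z) = (w+a_j,\ z+\beta_jw+c_j), \quad j = 1,2.
\end{gather*}
Here $\lambda>1$, $\ell>0$, the numbers $a_j,\beta_j,c_j$ are real, and the vectors $(a_j,\beta_j)$ generate
a lattice $\Lambda\subset\RR^2$ invariant under $\mathrm{diag}(\lambda,\lambda^{-1})$. The remaining Inoue
surfaces, of type $S^-$, are doubly covered by surfaces of type $S^+$.

Put $\kappa = 1$ for $S_M$ and $\kappa = 2$ for $S^+$. Then
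\[
\Omega = y^{-\kappa}\,\ii dw\wedge d\bar w\wedge\ii dz\wedge d\bar z, \qquad
\chi = \frac{\kappa}{4y^2}\,\ii dw\wedge d\bar w.
\]
The generators other than $\gamma_0$ generate a normal subgroup $\Gamma_0$, which acts cocompactly on each
level set of $y$. Thus $s = \log y$ fibres $X$ over the circle $\RR/(\log\lambda)\ZZ$, and $\Omega$ pushes
forward to a multiple of $ds$.

Every nonzero element $\xi = (\xi_1,\xi_2)$ of the dual lattice $\Lambda^*$ satisfies
\begin{equation}
|\xi_1|\,|\xi_2|^{3-\kappa}\geq c>0.
\label{eq:dioph}
\end{equation}
Indeed, the transpose of the diagonal map preserves both $\Lambda^*$ and this product. If the product were
very small, some iterate would make both components small, which is impossible since $\Lambda^*$ is
discrete. In particular $\xi_2\neq0$, so each leaf is dense in a fibre of $s$. The basic functions on $X$
are therefore the functions of $s$, and for these
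\begin{equation}
\ddb u = \kappa^{-1}(u''-u')\chi.
\label{eq:basic}
\end{equation}

We shall need a global frame. On $S_M$, choose $\nu$ with $\lambda^\nu = \mu$ and set
\[
Y_1 = y\del_x, \qquad Y_2 = y\del_y, \qquad Z_1-\ii Z_2 = 2y^\nu\del_z.
\]
On $S^+$, put $\tilde q = q-(\mathrm{Im}\,z_0)\log y/\log\lambda$ and set
\[
Y_1 = y\del_x+\tilde q\,\del_p, \qquad Y_2 = y\del_y+\tilde q\,\del_q, \qquad Z_1 = \del_p, \qquad
Z_2 = \del_q.
\]
These real vector fields are $\Gamma$-invariant and preserve $\Omega$. Moreover $[Z_1,Z_2] = 0$, and each
$[Y_i,Z_j]$ is a combination of $Z_1,Z_2$ with constant coefficients.

\medskip
The conclusions of Theorems \ref{thm:main} and \ref{thm:curv} descend to free quotients by finite groups,
so it suffices to treat these two cases.

Finally, let $\Delta = g^{i\bar\jmath}\del_i\del_{\bar\jmath}$ and $R = \tr_\omega\Ric(\omega)$. Along
\eqref{eq:crf} we have
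\begin{equation}
\del_t\log\omega^n = -R, \qquad \del_tR = \Delta R+|\Ric|^2, \qquad \del\omega(t) = \del\omega_0.
\label{eq:evol}
\end{equation}

\section{Existence}
By \cite[Theorem 1.2]{TW2}, the flow exists as long as $\omega_0-t\,\Ric(\omega_0)+\ddb u$ is positive for
some smooth $u$. Since $\omega_0+t\chi>0$, it exists for all $t\geq0$. We may write
\begin{equation}
\omega(t) = \omega_0+t\chi+\ddb\phi, \qquad
\del_t\phi = \log\frac{\omega^n}{\binom nk t^m\Omega}.
\label{eq:pot}
\end{equation}
Our aim in this section is to solve \eqref{eq:pot} up to an error $\calO(t^{-2})$.

On Inoue surfaces this rests on a small divisor problem. Its use in this context is due to Angella and
Tosatti \cite{AT}; we include a proof of the form we need.

\begin{lem}
\label{lem:cell}
In Case B, let $h\in\calC^\infty(X)$, and let $\bar h$ be its average over the fibres of $s$ with respect to
$dx\,dp\,dq$. Then $\chi\wedge\ddb\rho = (h-\bar h)\Omega$ for some $\rho\in\calC^\infty(X)$.
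\end{lem}

\begin{proof}
The equation is $\frac\kappa4y^{\kappa-2}\rho_{z\bar z} = h-\bar h$. On each level set of $y$ in
$(\HH\times\CC)/\Gamma_0$ it has at most one solution of mean zero. Indeed, integration by parts shows that
the difference of two solutions is constant along the leaves, and these are dense. It is therefore enough
to find a smooth $\Gamma_0$-invariant solution, since after normalization it is invariant under $\gamma_0$.

For $S_M$, expand in Fourier series on $(\RR\times\CC)/\Lambda$. We must divide by $|\xi_2|^2$, and by
\eqref{eq:dioph} this preserves the rapid decay of the coefficients and of their $y$-derivatives.

For $S^+$, write $h-\bar h = h_0+h_1$, where $h_0$ is the average in $p\in\RR/\ell\ZZ$. Then $h_0$ is a
function of $y$ and of $(x,q/y)\in\RR^2/\Lambda$, and the same argument applies to it. To treat $h_1$,
convolve in $z$ with the Green function of the cylinder $\CC/\ell\ZZ$, with its $p$-average removed. This
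kernel is integrable and decays exponentially in $|q|$. Expressing the coordinate vector fields in the
frame $Y_i,Z_j$, we see that each derivative of $h_1$ grows at most polynomially in $|q|$, locally uniformly
in $w$. So the convolution is smooth. It is $\Gamma_0$-invariant because $\Gamma_0$ acts on the variable $z$
by translations.
\end{proof}

\begin{prop}
\label{pr:corr}
In both cases the following hold, with all functions smooth.
\begin{enumerate}
\item[(i)] There are a function $\rho$ and a basic function $b$ such that $\alpha = \omega_0+\ddb\rho$ is
positive on $T\calF$ and $\chi^m\wedge\alpha^k = e^b\Omega$.
\item[(ii)] There is a unique basic function $\psi$ such that $\chi_\infty = \chi+\ddb\psi$ is transversally
positive and $\chi_\infty^m = e^{\psi-b}\chi^m$.
\item[(iii)] Let $Pu = \tr_{\alpha|_\calF}(\ddb u|_\calF)$, and let $\Delta_\infty$ be the Laplacian of
$\chi_\infty$ on basic functions. For every function $h$ there are a function $\rho_1$, a basic function
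$\psi_1$ and a constant $c_0$ such that $h+P\rho_1+\Delta_\infty\psi_1 = c_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider Case A. On each fibre $F$, (i) asks that $(\omega_0+\ddb\rho)^k$ be a constant multiple of the
volume form $\Omega/\chi^m$. By \cite{TW1}, such an equation on a compact Hermitian manifold has a smooth
solution, and the multiple and the metric are unique. We normalize $\rho$ to have mean zero on $F$.

By Gauduchon's theorem \cite{Ga}, the range of $P$ on $F$ consists of the functions with zero integral
against a smooth positive measure. Hence the linearization $(\rho',b')\mapsto P\rho'-b'$, with $\rho'$ of
mean zero, is an isomorphism between H\"older spaces. The implicit function theorem shows that $\rho$ and
$b$ depend smoothly on the fibre. The same isomorphism gives a smooth $\rho_1$ for which $h+P\rho_1$ is
basic, and we then obtain $\psi_1$ and $c_0$ from the Poisson equation on $B$. Statement (ii) is the theorem
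of Aubin and Yau \cite{Au,Y}.

In Case B, Lemma \ref{lem:cell} gives (i), with $e^b$ the average of $\chi\wedge\omega_0/\Omega$. By
\eqref{eq:basic}, (ii) is the equation
\[
1+\kappa^{-1}(\psi''-\psi') = e^{\psi-b}
\]
on the circle. The constants $\min b$ and $\max b$ are a subsolution and a supersolution, so a solution
exists, and it is unique by the maximum principle. For (iii), note that
$Pu = e^{-b}\chi\wedge\ddb u/\Omega$, so the lemma yields $h+P\rho_1 = \bar h$. It remains to solve
$\psi_1''-\psi_1' = \kappa e^{\psi-b}(c_0-\bar h)$, which is possible once $c_0$ is chosen so that the right
side has mean zero.
\end{proof}

By (i), $\alpha$ is Chern-Ricci flat on each leaf. By (i) and (ii),
$\chi_\infty^m\wedge\alpha^k = e^\psi\Omega$. Now apply (iii) to
\[
h = \frac m{k+1}\,\frac{\chi_\infty^{m-1}\wedge\alpha^{k+1}}{\chi_\infty^m\wedge\alpha^k},
\]
and define
\begin{align*}
\Phi &= t\psi+\rho+\psi_1+c_0\log t+t^{-1}\rho_1,\\
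\hat\omega &= \omega_0+t\chi+\ddb\Phi = t\chi_\infty+\alpha+\ddb\psi_1+t^{-1}\ddb\rho_1.
\end{align*}
There is a $t_0$ such that for $t\geq t_0$, the form $\hat\omega$ is a metric uniformly equivalent to
$\omega_0+t\chi$. Any product of more than $m$ of the forms $\chi_\infty$, $\ddb\psi_1$ vanishes. Therefore
$t^{-m}\hat\omega^n$ is a polynomial in $1/t$, and
\begin{equation}
\log\frac{\hat\omega^n}{\binom nk t^m\Omega}
= \psi+\frac{h+P\rho_1+\Delta_\infty\psi_1}{t}+\calO(t^{-2}) = \del_t\Phi+r.
\label{eq:approx}
\end{equation}
Here $r = t^{-2}r_0(\cdot,1/t)$, with $r_0$ smooth up to $1/t = 0$. The function $V = \phi-\Phi$ then
satisfies
\begin{equation}
\omega = \hat\omega+\ddb V, \qquad \del_tV = \log\frac{\omega^n}{\hat\omega^n}+r.
\label{eq:V}
\end{equation}

The metrics $\hat\omega(t)$ have uniformly bounded local geometry. To see this, fix a finite foliated
atlas, and near a point $(w_0,z_0)$ use the coordinates
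\begin{equation}
\big(\sqrt T\,(w-w_0),\ z-z_0\big)
\label{eq:unit}
\end{equation}
on a ball of fixed radius. For $|t-T|\leq1$, the coefficients of $\hat\omega(t)$ are uniformly positive
definite. All their derivatives in space and time are bounded independently of $T$, as are those of $r$.

\section{A priori bounds, I}
The estimates in this section come from the maximum principle. From now on $t\geq t_0$, and constants are
independent of $t$.

\begin{prop}
\label{pr:barrier}
$|V|\leq C$.
\end{prop}

\begin{proof}
At a spatial maximum of $V$ we have $\omega\leq\hat\omega$, so $\del_tV\leq r$. At a spatial minimum,
$\del_tV\geq r$. Since $\sup_X|r|$ is integrable in $t$, the assertion follows.
\end{proof}

The next step plays the role of the monotonicity of $t^{-1}g(t)$ in \cite{IMS}. The Aronson-B\'enilan
inequality is one-sided, but together with the barrier it controls the volume form from both sides.

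\begin{prop}
\label{pr:ab}
The volume form $t^{-n}\omega^n$ is nonincreasing, and
\[
|\del_tV|+\Big|\log\frac{\omega^n}{\hat\omega^n}\Big|\leq Ct^{-1/2}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:evol}, $\del_tR\geq\Delta R+R^2/n$, so $R\geq-n/t$. This is the first assertion. It follows
that $\del_t^2\phi = -R-m/t\leq k/t$, and hence $\del_t^2V\leq C/t$. For large $t$, Taylor's formula now
gives
\[
V(t\pm\sqrt t)\leq V(t)\pm\sqrt t\,\del_tV(t)+C.
\]
Proposition \ref{pr:barrier} yields $|\del_tV|\leq Ct^{-1/2}$, and \eqref{eq:V} gives the rest.
\end{proof}

\begin{prop}
\label{pr:c2}
We have $C^{-1}\hat\omega\leq\omega\leq C\hat\omega$. In the coordinates \eqref{eq:unit}, all derivatives of
$V$ in space and time are bounded independently of $T$.
\end{prop}

\begin{proof}
Put $\Upsilon = \tr_{\hat\omega}\omega$ and $\Upsilon' = \tr_\omega\hat\omega$. By Proposition \ref{pr:ab},
both are bounded below by a positive constant, and an upper bound for either gives one for the other.

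The pointwise computation of \cite[Proposition 3.1]{TW2} gives
\[
(\del_t-\Delta)\log\Upsilon\leq C\Upsilon'+C\Upsilon^{-1}\sqrt{\Upsilon'}\,|\nabla\log\Upsilon|_\omega.
\]
The constant depends only on the lower bound for $\Upsilon$ and on bounds, measured with $\hat\omega$, for
the curvature of $\hat\omega$, for its torsion and $\del\omega_0$, and for the first covariant derivatives of
these last two. All of these are uniform by \eqref{eq:unit}, because $\del\omega_0 = \del\hat\omega$. The
reference metric in \cite{TW2} is fixed. The time dependence of ours adds a term of size
$|\del_t\hat\omega|_{\hat\omega}\leq C/t$, which is absorbed by $C\Upsilon'$.

Let $U = V-\inf V+1$, where the infimum is over space and time. Following a device of Phong and Sturm
\cite{PS}, consider
\[
Q = \log\Upsilon-AU+U^{-1}.
\]
We have $(\del_t-\Delta)U = \del_tV-n+\Upsilon'\geq\Upsilon'-C$. Suppose that the maximum of $Q$ on
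$X\times[t_0,T]$ occurs at a time later than $t_0$. At that point $\nabla\log\Upsilon = (A+U^{-2})\nabla U$,
and so
\begin{align*}
0&\leq C\Upsilon'+C(A+1)\Upsilon^{-1}\sqrt{\Upsilon'}\,|\nabla U|_\omega-2U^{-3}|\nabla U|_\omega^2
-(A+U^{-2})(\Upsilon'-C)\\
&\leq\big(C_1+C_1(A+1)^2\Upsilon^{-2}-A\big)\Upsilon'+C(A+1),
\end{align*}
where $C_1$ does not depend on $A$. Take $A = 2C_1+1$. Then either $\Upsilon\leq A+1$ or $\Upsilon'\leq C$
at this point. Since $U$ is bounded, $Q$ is bounded above independently of $T$. This proves the first
assertion.

In the coordinates \eqref{eq:unit}, equation \eqref{eq:V} is now a uniformly parabolic complex
Monge-Amp\`ere equation with uniformly smooth data, and $V$, $\del_tV$ and $\ddb V$ are bounded. The interior
Evans-Krylov estimate for such equations \cite{Gi,Chu} bounds $V$ in a parabolic H\"older space
$\calC^{2,\beta}$. Schauder estimates give the higher derivatives.
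\end{proof}

\section{A priori bounds, II}
The bounds just obtained lose a factor $\sqrt t$ for each transversal derivative when they are measured
with $\omega_0$. We now remove this loss.

\begin{thm}
\label{thm:est}
In Cases A and B, for every $N$ and all $t\geq1$,
\[
\|\omega-t\chi_\infty\|_{\calC^N}+t\,\|(\omega-\alpha)|_\calF\|_{\calC^N}
+t\,\|\Ric(\omega)+\chi_\infty\|_{\calC^N}\leq C_N,
\]
where the norms are taken with respect to $\omega_0$.
\end{thm}

The proof has two parts. We first show that the limits of the flow at infinite time, taken without
rescaling, are rigid. This makes \eqref{eq:V} a small perturbation of a linear equation, to which we then
apply an estimate in Sobolev spaces.

\begin{prop}
\label{pr:liouville}
$\sup_X|\ddb V|_{\hat\omega}\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
Suppose that $|\ddb V|_{\hat\omega}\geq\epsilon$ at points $(x_j,t_j)$ with $t_j\to\infty$ and
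$x_j\to x_\infty$. Let $w_j$ be the transversal coordinate of $x_j$, and substitute $w = w_j+t_j^{-1/2}W$.

In Case A, we do this in a smooth trivialization of $f$ near the fibre $F$ through $x_\infty$. The complex
structures and the metrics $\hat\omega(t_j)$ converge smoothly on compact sets to those of the product
$X_\infty = \CC^m\times F$. The limit metric $\hat\omega_\infty$ is the sum of a constant form and
$\alpha|_F$. In Case B, we work on $\HH\times\CC$ with a convergent sequence of lifts of the $x_j$. Since
$\alpha_{z\bar z}$ depends only on $y$, the limit is $X_\infty = \CC^2$ with a constant metric
$\hat\omega_\infty$. In both cases a group of translations preserves $\hat\omega_\infty$ and acts cocompactly
on $X_\infty$.

By Propositions \ref{pr:barrier}--\ref{pr:c2}, a subsequence of $V(\cdot,t_j)$ converges to a function $v$
which is bounded together with all its derivatives, and
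\[
\omega_v := \hat\omega_\infty+\ddb v\geq C^{-1}\hat\omega_\infty, \qquad
\omega_v^n = \hat\omega_\infty^n.
\]
Let $D$ be the generator of a one-parameter group of translations. Differentiating the equation gives
$\tr_{\omega_v}\ddb(Dv) = 0$.

Suppose that $\sup Dv>0$. Passing to a limit of translates of $v$, we obtain a solution $v'$ with the same
bounds for which $Dv'$ attains this supremum. By the strong maximum principle $Dv'$ is a positive constant,
which is impossible because $v'$ is bounded. The same applies to $-D$, so $v$ is translation invariant.

In Case B this means that $v$ is constant. In Case A, $v$ is a function on the compact manifold $F$ with
$(\alpha+\ddb v)^k = \alpha^k$, and it is constant by the strong maximum principle. Either way we contradict
the choice of $(x_j,t_j)$.
\end{proof}

We next introduce the norms in which the equation will be treated. Let $\tau = \log t$ and
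$\delta = t^{-1/2}$. Consider three $\calC^\infty(X)$-modules of differential operators on $X$.
\begin{itemize}
\item $\calP_0$ consists of all operators of order at most two.
\item $\calP_1\subset\calP_0$ consists of those which annihilate all local basic functions. It is generated
by the operators $Z$ and $UZ$, where $U,Z$ are vector fields and $Z$ is tangent to $\calF$.
\item In Case A, $\calP_2\subset\calP_1$ consists of the operators which differentiate only along the
fibres. In Case B, it is generated by the $Z_iZ_j$.
\end{itemize}
If exactly $j$ of the vector fields $U,U'$ are required to be tangent to $\calF$, then
$u\mapsto(\ddb u)(U,U')$ belongs to $\calP_j$. In particular, $P\in\calP_2$.

Write $\|\cdot\|_{N,I}$ for the norm of the Sobolev space $H^N(X\times I)$, where $I$ is an interval of the
variable $\tau$ and the metric is $g_0+d\tau^2$. Define
\[
[u]_{N,I} = \|\del_\tau u\|_{N,I}+\sum_{j=0}^2\sum_D\|\delta^{-j}Du\|_{N,I},
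\]
where $D$ runs over a fixed finite set of generators of $\calP_j$.

Fix a smooth complex subbundle $\calH$ complementary to $T\calF$, and set
\[
Lu = \tr_{\chi_\infty}(\ddb u|_\calH), \qquad \calL = \del_\tau-\delta^{-2}P-L.
\]
The operator $L$ agrees with $\Delta_\infty$ on local basic functions. We prove in the appendix that for all
large $j$,
\begin{equation}
[u]_{N,[j,j+1]}\leq C_N\big(\|\calL u\|_{N,[j-1,j+2]}+\|u\|_{0,[j-1,j+2]}\big),
\label{eq:lin}
\end{equation}
with $C_N$ independent of $j$.

\begin{proof}[Proof of Theorem \ref{thm:est}]
Let $S$ be the endomorphism which equals $\delta^{-1}$ on $T\calF$ and $1$ on $\calH$. Put
\[
G = \delta^2\hat\omega(S\cdot,S\cdot), \qquad H = (\ddb V)(S\cdot,S\cdot).
\]
Then $G$ is a polynomial in $\delta$ with smooth coefficients, and its constant term is the Hermitian metric
$G_0 = \alpha|_\calF\oplus\chi_\infty|_\calH$. Moreover,
\[
\|H\|_{N,I}\leq C[V]_{N,I}, \qquad \tr(G_0^{-1}H) = \delta^{-2}PV+LV.
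\]
The endomorphism $\delta^2G^{-1}H$ has the same eigenvalues as $\hat\omega^{-1}\ddb V$. Hence
$\sup_X|\delta^2H|\to0$ by Proposition \ref{pr:liouville}. With $\mathcal Q(E) = \log\det(1+E)-\tr E$,
equation \eqref{eq:V} becomes
\begin{equation}
\calL V = \tr\big((G^{-1}-G_0^{-1})H\big)+\delta^{-2}\mathcal Q(\delta^2G^{-1}H)+\delta^2r_0.
\label{eq:pert}
\end{equation}

Let $I = [j-1,j+2]$. The first term on the right of \eqref{eq:pert} has norm at most
$Ce^{-j/2}\|H\|_{N,I}$. Since $\mathcal Q$ vanishes to second order at zero, Moser's product and composition
inequalities \cite[Chapter 13, \S3]{Ta} give
\[
\|\mathcal Q(G^{-1}E)\|_{N,I}\leq C\|E\|_{L^\infty}\|E\|_{N,I}
\]
whenever $\|E\|_{L^\infty}$ is small. So the second term has norm at most
$C\sup_{X\times I}|\delta^2H|\cdot\|H\|_{N,I}$. The third term is bounded.

Put $A_j = [V]_{N,[j,j+1]}$. Combining these estimates with \eqref{eq:lin} and Proposition \ref{pr:barrier},
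we obtain
\begin{equation}
A_j\leq\eta_j(A_{j-1}+A_j+A_{j+1})+C, \qquad \eta_j\to0.
\label{eq:rec}
\end{equation}
By Proposition \ref{pr:c2}, each derivative of $V$ grows at most like a power of $t$, so $A_j\leq e^{Kj}$ for
some $K = K(N)$.

Let $\theta = e^{-K-1}$, and choose $j_0$ so that \eqref{eq:rec} holds with $3\eta_j\leq\theta/2$ for
$j\geq j_0$. For fixed $j\geq j_0$, the number
\[
M = \sup_{i\geq j_0-1}\theta^{|i-j|}A_i
\]
is finite. By \eqref{eq:rec}, $\theta^{|i-j|}A_i\leq M/2+C$ for every $i\geq j_0$. Therefore
$A_j\leq M\leq\max\{A_{j_0-1},2C\}$.

As $N$ is arbitrary, Sobolev embedding on $X\times[j,j+1]$ shows that $V$ and $H$ are bounded in every
$\calC^N(X)$, uniformly in time. The first two terms in the theorem are now bounded by the definition of
$\hat\omega$, since $\ddb V|_\calF = t^{-1}H|_\calF$. Also,
\[
\log\frac{\omega^n}{\hat\omega^n} = \log\det(1+t^{-1}G^{-1}H) = \calO(t^{-1})
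\]
in every $\calC^N$. With \eqref{eq:approx}, this gives $\Ric(\omega) = -\chi-\ddb\psi+\calO(t^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:fib}]
Theorem \ref{thm:est} gives the smooth convergence of $t^{-1}\omega$ and of $\omega|_\calF$. Since
$\omega\geq C^{-1}(\omega_0+t\chi)$, it also gives $|\Ric(\omega)|_\omega\leq C/t$.

For the Gromov-Hausdorff limit, let $\pi$ be the map $f$ in Case A and the map $s$ in Case B. Give the
target the metric induced by $\chi_\infty$; on the circle this is $\frac\kappa2e^{\psi-b}ds^2$. By
Proposition \ref{pr:liouville} and Theorem \ref{thm:est},
\[
(1-o(1))\chi_\infty\leq t^{-1}\omega\leq\chi_\infty+Ct^{-1}\omega_0.
\]
Thus $\pi$ is $(1+o(1))$-Lipschitz. Curves in the target lift to curves of asymptotically the same length,
along $\calH$ in Case A and along $Y_2$ in Case B. It remains to see that the diameters of the fibres of
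$\pi$ tend to zero. The distance between two given points of one leaf does so. The distance functions are
uniformly Lipschitz with respect to $\omega_0$, and each leaf is dense in its fibre. By compactness, the
distance therefore tends to zero uniformly on pairs of points in a common fibre.

Next suppose that $X$ is a surface and $\omega_0$ is Gauduchon. For every basic $u$,
\[
0 = \int_X\alpha\wedge\ddb u = \int_Xe^b(\tr_\chi\ddb u)\,\Omega.
\]
On an elliptic bundle, this says that $e^b$ is harmonic on $B$. On an Inoue surface, it says by
\eqref{eq:basic} that $(e^b)''+(e^b)' = 0$ on the circle. In both cases $b$ is constant, so $\psi = b$ and
$\chi_\infty = \chi$.

Finally, let $\chi' = \chi+\ddb\psi$ be transversally positive, with $\psi$ basic, and put
$b = \psi-\log(\chi'/\chi)$. Any Hermitian metric can be changed conformally so that
$\chi\wedge\omega_0 = e^b\Omega$. For this initial metric, $\chi_\infty = \chi'$.
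\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curv}]
We work in finitely many charts $(w,z)$ as in the introduction. In these, $\alpha_{z\bar z}$ and the
coefficient of $\chi_\infty$ depend only on $w$. By Theorem \ref{thm:est}, in every $\calC^N$,
\[
g_{z\bar z} = \alpha_{z\bar z}(w)+\calO(t^{-1}), \qquad g_{w\bar z} = \calO(1), \qquad
g_{w\bar w} = t(\chi_\infty)_{w\bar w}+\calO(1).
\]
Hence $g^{z\bar z} = \calO(1)$, and the other entries of the inverse matrix are $\calO(t^{-1})$. Insert this
into
\[
R_{i\bar\jmath k\bar l} = -\del_i\del_{\bar\jmath}g_{k\bar l}
+g^{p\bar q}\,\del_ig_{k\bar q}\,\del_{\bar\jmath}g_{p\bar l}.
\]
The component with four indices $w$ is $\calO(t)$, and all the others are $\calO(1)$.

Suppose that at most one index is $w$. Then one of the pairs $(i,k)$, $(j,l)$ is $(z,z)$. Since
$g^{p\bar q}\del_zg_{z\bar q} = \calO(t^{-1})$, the quadratic term is $\calO(t^{-1})$. The expression
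$\del_zg_{w\bar z}-\del_wg_{z\bar z}$ is independent of $t$ by \eqref{eq:evol}. Therefore, up to conjugation,
these components are
\[
R_{z\bar zz\bar z} = \calO(t^{-1}), \qquad R_{w\bar zz\bar z} = \calO(t^{-1}), \qquad
R_{z\bar zw\bar z} = -\Theta+\calO(t^{-1}).
\]
The frame $\del_z$, $t^{-1/2}\del_w$ is uniformly equivalent to an orthonormal one. In it, every component of
the curvature is $\calO(t^{-1})$, except for the last one above and its conjugate. These have modulus
$t^{-1/2}|\Theta|+\calO(t^{-3/2})$, which proves the dichotomy.

The condition $\Theta\not\equiv0$ is open. For density, let $u$ be a small function supported in a chart,
and put $\gamma = u\,dw$. Adding $\bar\del\gamma+\del\bar\gamma$ to $\omega_0$ preserves the Gauduchon
condition and changes $\Theta$ by $\ii\,u_{z\bar z\bar z}$, which can be chosen not to vanish identically.
\end{proof}

\section{Appendix: the linear estimate}
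The following statement contains \eqref{eq:lin}.

\begin{prop}
Let $I,I'$ be compact intervals with $I$ in the interior of $I'$, and let $N\geq0$. There is a constant $C$
such that, for all sufficiently large $\sigma$ and all smooth $u$,
\[
[u]_{N,\sigma+I}\leq C\big(\|\calL u\|_{N,\sigma+I'}+\|u\|_{0,\sigma+I'}\big).
\]
\end{prop}

\begin{proof}
We first reduce to $N = 0$. Choose finitely many vector fields $U$ spanning $TX$. In Case A we take fields
which project to $B$, and in Case B we take the frame $Y_i,Z_j$. Commutation with each $U$ preserves each
$\calP_j$. Adjoin $\del_\tau$ to this family. Then $[U,\calL]\in\delta^{-2}\calP_2+\calP_0$, and so on any
interval
\begin{gather*}
[u]_N\leq C\Big([u]_{N-1}+\sum_U[Uu]_{N-1}\Big),\\
\|\calL Uu\|_{N-1}+\|Uu\|_0\leq C\big(\|\calL u\|_N+[u]_{N-1}\big).
\end{gather*}
Induction on $N$, using an intermediate interval, completes the reduction.

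A cutoff in $\tau$ changes $\calL u$ only by a bounded multiple of $u$. It is thus enough to show that
\begin{equation}
[u]_0\leq C(\|\calL u\|+\|u\|)
\label{eq:zero}
\end{equation}
for $u$ compactly supported in time in $\sigma+I'$, where $\|\cdot\|$ is the $L^2$ norm in space and time.
We may modify $\calL$ by a fixed element of $\calP_1$, since this contributes at most $Ce^{-\sigma/2}[u]_0$.
We may also modify it by a fixed first order operator on $X$, since this contributes at most
$\eta[u]_0+C_\eta\|u\|$ for any $\eta>0$.

\medskip
\noindent\emph{Case A.} Fix a fibre $F = f^{-1}(w_0)$, and let $P_0$ be the restriction of $P$ to $F$. We
claim that for $\mathrm{Re}\,\zeta\geq0$,
\begin{equation}
|\zeta|\,\|v\|_{L^2(F)}+\|dv\|_{H^1(F)}\leq C\|(\zeta-P_0)v\|_{L^2(F)}.
\label{eq:res}
\end{equation}
Use the measure on $F$ against which the range of $P_0$ integrates to zero. Then $P_0$ preserves the
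splitting into constants and functions of mean zero. The claim is trivial for constants, so let $v$ have
mean zero and put $h = (\zeta-P_0)v$.

We have $P_0 = P_s+\Xi$, where $P_s$ is elliptic, self-adjoint and nonpositive, and $\Xi$ is a real
divergence free vector field. Hence $\langle-P_sv,v\rangle\leq\mathrm{Re}\langle h,v\rangle$, and the
Poincar\'e inequality gives $\|v\|_{H^1}\leq C\|h\|$. It follows that
\[
|\zeta|^2\|v\|^2+\|P_sv\|^2\leq\|(\zeta-P_s)v\|^2\leq C\|h\|^2,
\]
which proves \eqref{eq:res}.

Now trivialize $f$ smoothly over a ball about $w_0$. Modulo $\calP_1$, the operator $L$ is $\Delta_\infty$
acting in the variable $w$. Freezing coefficients at $(w_0,\tau_0)$ gives
\[
\calL_0 = \del_\tau-e^{\tau_0}P_0-\Delta_w
\]
on $\RR^{2m}\times F\times\RR$, where $\Delta_w$ is the Euclidean Laplacian after a linear change of $w$.
Take the Fourier transform in $(w,\tau)$, with dual variables $(\xi,\vartheta)$, and apply \eqref{eq:res}
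with $\zeta = e^{-\tau_0}(|\xi|^2+\ii\vartheta)$. By Plancherel's theorem,
\[
\|\del_\tau u\|+\|\nabla_w^2u\|+e^{\tau_0}\big(\|\nabla_Fu\|+\|\nabla_F^2u\|\big)\leq C\|\calL_0u\|,
\]
with $C$ independent of $\tau_0$. Integration by parts then bounds $e^{\tau_0/2}\|\nabla_w\nabla_Fu\|$ as
well.

If $u$ is supported sufficiently near $(w_0,\tau_0)$ in $B\times\RR$, the error made in freezing the
coefficients is a small multiple of $[u]_0$. The size of this neighbourhood does not depend on $\tau_0$. So
\eqref{eq:zero} holds for such $u$. A partition of unity in $(w,\tau)$ gives the general case, because it
commutes with $P$ and its commutator with $\del_\tau-L$ is a first order operator on $X$.

\medskip
\noindent\emph{Case B.} After the permitted modifications, $\calL = \del_\tau+e^\tau K_1+K_2$, where
\[
K_1 = -a(Z_1^2+Z_2^2), \qquad K_2 = -\sum_iY_i\,a'\,Y_i,
\]
and $a,a'$ are positive basic functions. Both operators are symmetric and nonnegative with respect to
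$\Omega$. Write $Zu$ and $YZu$ for the collections $(Z_ju)$ and $(Y_iZ_ju)$. Then
\begin{equation}
\|e^{\tau/2}Zu\|^2\leq C\langle u,e^\tau K_1u\rangle\leq C\|u\|\,\|e^\tau K_1u\|.
\label{eq:interp}
\end{equation}

Expand $\|\calL u\|^2$. Two of the cross terms are
\[
2\langle\del_\tau u,K_2u\rangle = 0, \qquad
2\langle\del_\tau u,e^\tau K_1u\rangle = -\langle u,e^\tau K_1u\rangle.
\]
For the third, note that $Z_ja' = 0$ and that $[Y_i,Z_j]$ is a constant combination of $Z_1,Z_2$. Thus
$[Z_j,K_2]u$ is a combination of $YZu$ and $Zu$, and two integrations by parts give
\[
\langle e^\tau K_1u,K_2u\rangle = \sum_j\langle e^\tau aZ_ju,Z_jK_2u\rangle
\geq c\|e^{\tau/2}YZu\|^2-C\|e^{\tau/2}Zu\|^2.
\]
Using \eqref{eq:interp} to absorb the negative terms, we obtain
\[
\|\del_\tau u\|+\|e^\tau K_1u\|+\|K_2u\|+\|e^{\tau/2}YZu\|+\|e^{\tau/2}Zu\|
\leq C(\|\calL u\|+\|u\|).
\]
Since $Z_1,Z_2$ commute and preserve $\Omega$, we have $\|e^\tau Z_iZ_ju\|\leq C\|e^\tau K_1u\|$. Finally,
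$K_1+K_2$ is elliptic on $X$, so it controls the operators in $\calP_0$. This proves \eqref{eq:zero}.
\end{proof}

\end{document}
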